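\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title{Hausdorff Dimension for Riemann's Function and Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hausdorff dimension of graphs and images of fractional Eichler integrals of modular forms. In particular, the graph of Riemann's function $\sum n^{-2}\sin(\pi n^2x)$ has dimension $5/4$, and the plane curve $\sum n^{-2}\e^{\pi\I n^2x}$ has dimension $4/3$. The proof combines the nearly modular property with Hochman's inverse theorem for entropy.
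\end{abstract}

\maketitle

\section{Introduction}

The fine structure of Riemann's function
\[
R(x)=\sum_{n=1}^\infty\frac{\sin(\pi n^2x)}{n^2}
\]
is governed by the modularity of the theta series. Hardy~\cite{Hardy} proved that $R$ has no derivative at irrational points, and Gerver~\cite{Gerver} found rational points where it has one. Duistermaat~\cite{Duis} described its approximate self-similarity, and Jaffard~\cite{Jaff} computed its spectrum of singularities. Chamizo and C\'ordoba~\cite{CC} showed that the graph has box dimension $5/4$, and Chamizo~\cite{Cham} extended this to fractional integrals of other modular forms. For the Hausdorff dimension these results give only upper bounds. The complex version
\begin{equation}\label{vortex}
\phi(t)=\I t+\sum_{n\ne0}\frac{1-\e^{-4\pi^2\I n^2t}}{4\pi^2n^2}
\end{equation}
arises as a limit of trajectories of corners of vortex filaments~\cite{HV,BV}. Eceizabarrena~\cite{Ece} proved $1\le\dimH\phi(\R)\le4/3$ and left the exact value open. The corresponding problem for the Weierstrass function was solved in Refs.~\cite{BBR,Shen,RS}, using a functional equation under $x\mapsto bx$. We know of no earlier determination of either Hausdorff dimension for Riemann's function.

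Our starting point is the work of Hikami~\cite{Hik} on the torus link $T(2,2m)$. Following Lawrence and Zagier~\cite{LZ,Zag1}, he identified Kashaev's invariant with a boundary value of the half-integral of a theta series. A modular substitution in the integral shows that such boundary values are modular up to a regular period function. This nearly modular property is the model for quantum modular forms~\cite{Zag2}. We use it for integrals of higher order, whose boundary values are continuous, and we prove
\begin{equation}\label{main}
\dimH\graph(R|_J)=\frac54,\qquad \dimH\phi(J)=\frac43
\end{equation}
for every interval $J$. More generally, integrate a form of weight $k$ to order $\alpha$, where $H=\alpha-k/2$ lies in $(0,1)$, and $\alpha>k$ if the form is not cuspidal. Then the graph of the real part has dimension $2-H$, and the image has dimension $\min(2,1/H)$. Theorem~\ref{thm:main} gives this together with its vector-valued version.

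The obstacle to a lower bound is that different small pieces of the curve might almost coincide. By the nearly modular property, each piece is the whole function multiplied by an automorphy factor, plus a Lipschitz term. Different pieces have different automorphy factors, and a Lipschitz term cannot cancel a nonzero multiple of a rough function. This separates the pieces at an exponential scale. We pass from separation to dimension by the method of Hochman~\cite{Hoch1,Hoch2}, with a linearization of the kind used in Refs.~\cite{BHR,RS}. His inverse theorem is the one deep result which we quote.

Section~\ref{sec:eichler} contains the analytic facts on Eichler integrals. In section~\ref{sec:farey} we restrict a nearly modular function to a Cantor set built from Farey intervals, and prove the separation estimate. Section~\ref{sec:entropy} bounds the entropy of its values from below. The dimension formulae are proved in section~\ref{sec:dim}. Section~\ref{sec:ex} gives examples, beginning with eq.~\eqref{main}.

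\section{Eichler Integral and Nearly Modular Property}\label{sec:eichler}

Intervals have positive length, and $\osc(F,J)$ is the diameter of $F(J)$. We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ for $A\lesssim B\lesssim A$.

Let $\mathcal P$ be the monoid of matrices in $SL(2;\Z)$ with nonnegative entries. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put $j_g(\tau)=c\tau+d$, so that the M\"obius map $g$ has derivative $g'=j_g^{-2}$. Let $0<H<1$, and let $F:(0,\infty)\to\R^D$ be continuous. We call $g\in\mathcal P$ \emph{admissible} if the period function
\begin{equation}\label{period}
P_g=F\circ g-(g')^H F
\end{equation}
is locally Lipschitz on $(0,\infty)$. We say that $F$ is \emph{nearly modular with exponent $H$} if there is a finite set $\mathcal B\subset\mathcal P$ such that $\gamma\mathcal B$ contains an admissible matrix for every $\gamma\in\mathcal P$. We say that $F$ is \emph{non-degenerate} if there is no unit vector $u$ for which $u\cdot F$ is Lipschitz on some interval.

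Let $f\neq0$ be a modular form of weight $k>0$ on a subgroup $\Gamma\subset SL(2;\Z)$ of finite index, holomorphic on the upper half plane and at the cusps. Thus
\[
f(g\tau)=v(g)\,j_g(\tau)^k f(\tau)\qquad(g\in\Gamma)
\]
with the principal branch. We always assume that $v$ takes values in a finite group of roots of unity. Then $f(\tau)=\sum_{n\ge0}c_n\e^{2\pi\I n\tau/N}$ for some integer $N$. Fix $\alpha$ such that
\begin{equation}\label{range}
0<H=\alpha-\frac k2<1,\qquad\text{and $\alpha>k$ unless $f$ is a cusp form.}
\end{equation}
The Eichler integral of order $\alpha$ is
\begin{equation}\label{eichler}
F(z)=\sum_{n=1}^\infty\frac{c_n}{n^\alpha}\,\e^{2\pi\I nz/N}
=\frac{(2\pi/N)^\alpha}{\Gamma(\alpha)}\int_0^\infty\bigl(f(z+\I t)-c_0\bigr)\,t^{\alpha-1}\dd t .
\end{equation}

Put $y=\im\tau$ and $\hgt(\tau)=\max_{\gamma\in SL(2;\Z)}\im\gamma\tau$. Since $y^{k/2}|f(\tau)|$ is $\Gamma$-invariant, we have
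\begin{equation}\label{growth}
y^{k/2}|f(\tau)|\lesssim
\begin{cases}1&\text{for a cusp form,}\\ \hgt(\tau)^{k/2}&\text{in general.}\end{cases}
\end{equation}
For $y\le1$ we have $\hgt(\tau)\le1/y$, so $|f(\tau)|\lesssim y^{-\alpha_0}$ with some $\alpha_0<\alpha$. Hence $F(x+\I y)$ converges uniformly as $y\searrow0$. Its limit is a continuous periodic function on $\R$, again denoted by $F$.

The following transformation law is known in various forms~\cite{Duis,Cham,Pas}. We derive the form we need by the substitution used in Refs.~\cite{LZ,Hik}.

\begin{prop}\label{prop:nearly}
For $g\in\Gamma\cap\mathcal P$, the function $F(gx)-v(g)\,j_g(x)^{-2H}F(x)$ is locally Lipschitz on $(0,\infty)$. The function $F$ is nearly modular with exponent $H$, and the admissible matrices in the definition can be chosen depending only on $\Gamma$ and $v$.
\end{prop}

\begin{proof}
Write $j=j_g$, and let $\equiv$ denote equality up to a smooth function of $x>0$. For any fixed $\tau_0$ in the upper half plane, eq.~\eqref{eichler} gives
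\[
F(x)\equiv C\int_x^{\tau_0}f(\tau)\,(\tau-x)^{\alpha-1}\dd\tau ,
\]
with $C$ independent of $\tau_0$. As $\alpha_0<\alpha$, any path leaving $x$ non-tangentially may be used. Apply this to $F(gx)$ with $\tau_0=g(\I)$, and substitute $g\tau$ for $\tau$. From $g\tau-gx=(\tau-x)/(j(\tau)j(x))$ we get
\[
F(gx)\equiv C\,v(g)\int_x^{\I}f(\tau)\,j(\tau)^{k-\alpha-1}j(x)^{1-\alpha}(\tau-x)^{\alpha-1}\dd\tau .
\]
Since $k-2\alpha=-2H$, it follows that $F(gx)-v(g)j(x)^{-2H}F(x)\equiv C\,v(g)\,\Psi(x)$, where
\[
\Psi(z)=\int_z^{\I}f(\tau)\,B(\tau,z)\,(\tau-z)^\alpha\dd\tau,\qquad
B(\tau,z)=j(z)^{1-\alpha}\,\frac{j(\tau)^{k-\alpha-1}-j(z)^{k-\alpha-1}}{\tau-z}.
\]
The kernel $B$ is holomorphic for $\tau,z\notin(-\infty,0]$. Let $\re z$ lie in a compact subinterval of $(0,\infty)$, and let $0\le\im z\le1/2$. On the segment from $z$ to $\I$ we have $\im\tau\gtrsim|\tau-z|$. So $\Psi$ is continuous on this rectangle, and in its interior
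\[
|\Psi'(z)|\lesssim\int_0^1t^{\alpha-1-\alpha_0}\dd t<\infty .
\]
This proves the first assertion.

The image of a monoid in a finite group is a subgroup. Apply this to the image of $\mathcal P$ modulo a normal subgroup of finite index contained in $\Gamma$. We see that any $\gamma\in\mathcal P$ is moved into $\Gamma\cap\mathcal P$ by a right factor from a fixed finite subset of $\mathcal P$. On $\Gamma\cap\mathcal P$ the multiplier $v$ is multiplicative, because all $j_g$ are positive on $(0,\infty)$. A second right factor from a fixed finite set therefore makes $v$ equal to $1$.
\end{proof}

The next proof uses the wavelet inversion of Refs.~\cite{HT,Jaff}.

\begin{prop}\label{prop:rough}
The function $\re F$ is not Lipschitz on any interval.
\end{prop}

\begin{proof}
Let $\im z>0$. The integral $\int_\R\e^{\I\lambda x}(x-z)^{-\alpha-1}\dd x$ vanishes for $\lambda\le0$. For $\lambda>0$ it is a nonzero constant times $\lambda^\alpha\e^{\I\lambda z}$. Applying this to $F(x+\I\varepsilon)$ and letting $\varepsilon\searrow0$, we get
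\[
f(\xi+\I y)-c_0=C\int_\R\frac{\re F(x)-\re F(\xi)}{(x-\xi-\I y)^{\alpha+1}}\dd x .
\]
Suppose that $\re F$ is Lipschitz near $\xi_0$, and take $H<H'<\min(1,\alpha)$. As $F$ is bounded, the numerator is $O(|x-\xi|^{H'})$ for all $x\in\R$ and all $\xi$ near $\xi_0$. Hence
\[
y^{k/2}|f(\xi+\I y)|\lesssim y^{H'-H}+y^{k/2},
\]
which tends to $0$ as $\xi+\I y\to\xi_0$. But the left side is $\Gamma$-invariant, and every $\Gamma$-orbit accumulates at $\xi_0$. This forces $f=0$.
\end{proof}

The upper bounds will follow from the next estimate; compare Refs.~\cite{CC,Cham,Ece}.

\begin{prop}\label{prop:upper}
There is $p>1/H$ such that, for $0<q\le p$ and for the partition of $[0,N]$ into intervals $J$ of equal length $\delta\le1$,
\begin{equation}\label{oscsum}
\sum_J\osc(F,J)^q\lesssim\delta^{qH-1}.
\end{equation}
\end{prop}

\begin{proof}
Let $y\le1\le T$. If $\hgt(x+\I y)>T$, then $|x+d/c|<c^{-1}\sqrt{y/T}$ for some integers $c,d$ with $1\le c<(yT)^{-1/2}$. Such $x\in[0,N]$ form a set of measure $O(1/T)$. By eq.~\eqref{growth}, the norm in $L^p[0,N]$ thus satisfies
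\[
\|f(\cdot+\I y)-c_0\|_p\lesssim y^{-k/2}\qquad(y>0)
\]
for $p<2/k$, and for all $p$ if $f$ is a cusp form. By eq.~\eqref{range} we may take $p>1/H$. Cauchy's formula and eq.~\eqref{eichler} give
\[
\|F'(\cdot+\I y)\|_p\lesssim\int_0^\infty(y+t)^{-k/2-1}t^{\alpha-1}\dd t\lesssim y^{H-1}.
\]
Put $m_J(y)=\sup_{x\in J}|F'(x+\I y)|$. The mean value inequality on discs of radius $y/2$ yields $\sum_Jm_J(y)^p\lesssim y^{p(H-1)-1}$ for $y\le\delta$. Moreover
\[
\osc(F,J)\le2\int_0^\delta m_J(y)\dd y+\delta\,m_J(\delta).
\]
As $H>1/p$, Minkowski's inequality gives eq.~\eqref{oscsum} for $q=p$. H\"older's inequality gives it for $q<p$.
\end{proof}

\section{Farey Subsystem and Separation}\label{sec:farey}

From here through Theorem~\ref{thm:lower}, $F:(0,\infty)\to\R^D$ is any non-degenerate nearly modular function with exponent $H$. Fix a compact interval $I\subset(0,\infty)$ and two disjoint closed subintervals $I_0,I_1$.

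A Farey interval in $(0,\infty)$ is the image of $[0,\infty]$ under a matrix $\gamma\in\mathcal P$. Attach to it an admissible matrix $g\in\gamma\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)\mathcal B$. Then $g$ has positive entries, and $g([0,\infty])$ lies in the interior of the Farey interval. Let $g_*$ be attached to one fixed Farey interval in $I_0$. For a large integer $Q$, let $\mathcal A$ consist of $g_*$ and the matrices attached to the Farey intervals of order $Q$ contained in $I_1$. Put
\[
M=\max_{g\in\mathcal A}\max_Ij_g,\qquad s=\frac{\log|\mathcal A|}{2\log M}.
\]
We have $|\mathcal A|\gtrsim Q^2$ and $M\lesssim Q$, so
\begin{equation}\label{s1}
\liminf_{Q\to\infty}s\ge1 .
\end{equation}
In what follows, implied constants may depend on $F$, $I$ and $\mathcal A$.

The maps $g\in\mathcal A$ send $I$ onto disjoint subintervals of $I$, and they satisfy $g'\le\vartheta$ on $I$ for some $\vartheta<1$. Let $\Lambda$ be their attractor, and fix $x_0\in\Lambda$. For a word $w$ of length $|w|$ in the alphabet $\mathcal A$, let $g_w$ be the product of its letters, and put
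\[
\Lambda_w=g_w(\Lambda),\qquad r_w=\max_Ig_w',\qquad\rho_w=r_w^H .
\]
Let $\mu$ be the probability measure on $\Lambda$ with $\mu(\Lambda_w)=|\mathcal A|^{-|w|}$. For all $g\in\mathcal P$ we have $0\le j_g'(x)/j_g(x)\le1/x$. Hence $g_w'\asymp r_w$ on $I$, and
\begin{equation}\label{distortion}
r_{ww'}\asymp r_wr_{w'},\qquad M^{-2|w|}\le r_w\le\vartheta^{|w|},\qquad\mu(\Lambda_w)\le r_w^s .
\end{equation}

For $t\ge0$, let $W_t$ be the set of words $w$ such that $\rho_w\le2^{-t}$ and no proper prefix of $w$ has this property. For $w\in W_t$ we have $\rho_w\asymp2^{-t}$, the intervals $g_w(I)$ are disjoint, and the sets $\Lambda_w$ partition $\Lambda$. In particular, an interval of length $r$ has $\mu$-measure $O(r^s)$.

\begin{prop}\label{prop:iterate}
Put $P_w=P_{g_w}$. On $I$ we have
\begin{equation}\label{iterate}
F\circ g_w=(g_w')^HF+P_w,\qquad\Lip\bigl((g_w')^H\bigr)+\Lip(P_w)\lesssim\rho_w .
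\end{equation}
In particular $\osc(F,\Lambda_w)\lesssim\rho_w$. If $w$ is a power of $g_*$, the constants do not depend on $Q$.
\end{prop}

\begin{proof}
The bound for $(g_w')^H$ follows from that for $j_g'/j_g$. Iteration of eq.~\eqref{period} gives
\[
P_w(x)=\sum_{w=w_1gw_2}g_{w_1}'(g\,g_{w_2}x)^H\,P_g(g_{w_2}x),
\]
where we sum over the positions of a single letter $g$ in $w$. Each term has Lipschitz constant $\lesssim\rho_{w_1}r_{w_2}\lesssim\rho_w\,\vartheta^{(1-H)|w_2|}$, and these bounds form a geometric series.
\end{proof}

\begin{prop}\label{prop:osc}
For all sufficiently large $Q$ there is $c_*>0$ such that
\[
\osc(u\cdot F,\Lambda_w)\ge c_*\rho_w
\]
for all words $w$ and all unit vectors $u$.
\end{prop}

\begin{proof}
Suppose that there is no such $c_*$ for a given $Q$. Take a sequence of pairs $(u,w)$ with $\rho_w^{-1}\osc(u\cdot F,\Lambda_w)\to0$. Along a subsequence the vectors $u$ converge to some $u_Q$, and $\rho_w^{-1}(g_w')^H$ converges uniformly to a positive Lipschitz function $h$. By eq.~\eqref{iterate}, $h\,(u_Q\cdot F)$ is on $\Lambda$ a limit of uniformly Lipschitz functions. So $u_Q\cdot F$ is Lipschitz on $\Lambda$, say with constant $L$.

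Now let $w$ be a power of $g_*$. By eq.~\eqref{iterate}, the Lipschitz constant of $\rho_w^{-1}(g_w')^H(u_Q\cdot F)$ on $\Lambda$ is at most $Lr_w^{1-H}+C$, with $C$ independent of $Q$. Take $w$ so long that $Lr_w^{1-H}\le1$, and divide by $\rho_w^{-1}(g_w')^H$. We find that $u_Q\cdot F$ has a Lipschitz constant on $\Lambda$ which is independent of $Q$.

Every point of $I_1$ is within $2/Q$ of $\Lambda$. If the above happened for infinitely many $Q$, then $u\cdot F$ would be Lipschitz on $I_1$ for a limit point $u$ of the $u_Q$. This contradicts non-degeneracy.
\end{proof}

We fix such a $Q$. The next estimate is where the automorphy factors enter in an essential way.

\begin{prop}\label{prop:sep}
There is $K\ge1$ with the following property. For every nonempty word $w_0$, every unit vector $u$, every integer $n\ge1$ and all distinct $w,w'\in W_n$, the function
\[
\Delta=\rho_{w_0}^{-1}\,u\cdot\bigl(F\circ g_{w_0w}-F\circ g_{w_0w'}\bigr)
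\]
satisfies $\mu\{|\Delta|\le2^{-Kn}\}\le2^{-ns/H}$.
\end{prop}

\begin{proof}
Let $\ell$ be the bottom row of $g_{w_0}$ multiplied by $r_{w_0}^{1/2}$. Both entries of $\ell$ are $\asymp1$, since the last letter of $w_0$ has positive entries. Let $\ell_w(x)$ be the affine function with coefficient vector $\ell g_w$, and put $T=2^{n/(2H)}$. Then $\ell_w\asymp\ell_{w'}\asymp T$ on $I$, and the entries of $g_w$ are $O(T)$. By eq.~\eqref{iterate},
\begin{equation}\label{Delta}
\Delta=h\,(u\cdot F)+P,\qquad h=\ell_w^{-2H}-\ell_{w'}^{-2H},\qquad\Lip(h)+\Lip(P)\lesssim1 .
\end{equation}

We first bound $h$ from below. The monoid $\mathcal P$ is generated by the two matrices which act on row vectors by $(a,b)\mapsto(a+b,b)$ and $(a,b)\mapsto(a,a+b)$. Write the distinct matrices $g_w$ and $g_{w'}$ as words in these generators, say $g_w=\gamma\gamma_0$ and $g_{w'}=\gamma'\gamma_0$, where $\gamma_0$ is the longest common suffix.

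If one of $\gamma,\gamma'$ is empty, the coordinate sums of $\ell\gamma$ and $\ell\gamma'$ differ by $\gtrsim1$. Otherwise $\gamma$ and $\gamma'$ end in different generators. Then the first coordinate minus the second has opposite signs for $\ell\gamma$ and $\ell\gamma'$, and has modulus $\gtrsim1$ for both. In either case $|\ell\gamma-\ell\gamma'|\gtrsim1$. The entries of $\gamma_0^{-1}$ are $O(T)$, so $|\ell g_w-\ell g_{w'}|\gtrsim T^{-1}$. If $x_*$ minimizes $|\ell_w-\ell_{w'}|$ on $I$, it follows that
\begin{equation}\label{hlower}
|h(x)|\asymp T^{-2H-1}|\ell_w(x)-\ell_{w'}(x)|\gtrsim T^{-4}|x-x_*|\qquad(x\in I).
\end{equation}

Let $t=K_1n$ with a large integer $K_1$. Discard the sets $\Lambda_\sigma$ with $|\sigma|=t$ which come within $\vartheta^{(1-H)t/2}$ of $x_*$. Their total measure is $O(\vartheta^{s(1-H)t/2})$. Let $\sigma$ be a word with $t\le|\sigma|\le2t$ whose prefix of length $t$ was not discarded. Fix $z\in\Lambda_\sigma$ and put $\Omega=|h(z)|\rho_\sigma$. By eq.~\eqref{hlower},
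\[
\Omega/r_\sigma\gtrsim T^{-4}\,\vartheta^{-(1-H)t/2}.
\]
For large $K_1$ this exceeds any prescribed constant, for all $n\ge1$. By eq.~\eqref{Delta},
\[
\Delta(x)=\Delta(z)+h(z)\,u\cdot\bigl(F(x)-F(z)\bigr)+O(r_\sigma)\qquad(x\in\Lambda_\sigma).
\]
Prop.~\ref{prop:osc} now gives $\osc(\Delta,\Lambda_\sigma)\ge c_*\Omega/2$, so $|\Delta|\ge c_*\Omega/4$ at some point of $\Lambda_\sigma$. On the other hand, if $l_0$ is a large constant and $|\sigma'|=l_0$, then Prop.~\ref{prop:iterate} gives
\[
\osc(\Delta,\Lambda_{\sigma\sigma'})\le C\bigl(\Omega\,\vartheta^{Hl_0}+r_\sigma\bigr)\le c_*\Omega/8 .
\]
Thus on at least one of these sets $\Lambda_{\sigma\sigma'}$ we have everywhere
\[
|\Delta|\ge c_*\Omega/8>r_\sigma\ge M^{-4t}.
\]
Applying this successively for $|\sigma|=t,\,t+l_0,\,t+2l_0,\dots$ up to $2t$, we obtain
\[
\mu\{|\Delta|\le M^{-4t}\}\le\bigl(1-|\mathcal A|^{-l_0}\bigr)^{t/l_0}+O\bigl(\vartheta^{s(1-H)t/2}\bigr).
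\]
For large $K_1$ the right side is at most $2^{-ns/H}$. It remains to take $K\ge4K_1\log_2M$.
\end{proof}

\section{Entropy and Convolution}\label{sec:entropy}

We write $\Ent$ for Shannon entropy in base $2$. Let $[Y]_n$ be the dyadic cube of side $2^{-n}$ containing $Y$, and put $E_n(\nu)=\Ent([Y]_n)$ when $Y$ has law $\nu$. We use the following elementary facts. The entropy $\Ent([Y]_n)$ changes by $O(1)$ if $Y$ is moved by an isometry, multiplied by a constant $\asymp1$, or perturbed by $O(2^{-n})$. By concavity, $E_n(\xi*\nu)\ge E_n(\xi)-O(1)$.

The random component $\nu^{(i)}$ of a probability measure $\nu$ on $\R^d$ is defined as follows. Choose a dyadic cube of level $i$ with probability equal to its mass, condition $\nu$ on it, and rescale the cube to $[0,1)^d$. Then $\mathbb E\,E_l(\nu^{(i)})=E_{i+l}(\nu)-E_i(\nu)$. For measures with supports of bounded diameter, summation over $i$ gives
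\begin{equation}\label{multiscale}
\frac{E_m(\nu)}m=\frac1{m+1}\sum_{i=0}^m\frac{\mathbb E\,E_l(\nu^{(i)})}l+O\Bigl(\frac lm\Bigr).
\end{equation}

\begin{theorem}[Hochman {\cite[Theorem 2.8]{Hoch2}}]\label{thm:hochman}
Let $d,l\ge1$ be integers and let $R,\varepsilon>0$. There is $\delta_0>0$ such that the following holds for all sufficiently large $m$. Let $\xi,\nu$ be probability measures on $[-R,R]^d$ with
\[
E_m(\xi*\nu)<E_m(\xi)+\delta_0m .
\]
Then there are linear subspaces $V_0,\dots,V_m$ of $\R^d$ such that, for $i$ uniform in $\{0,\dots,m\}$ and for independently chosen components, with probability greater than $1-\varepsilon$ both of the following hold:
\begin{itemize}
\item $E_l(\xi^{(i)})\ge E_l(\pi_i\xi^{(i)})+(\dim V_i-\varepsilon)\,l$, where $\pi_i$ is the orthogonal projection onto $V_i^\perp$;
\item $\nu^{(i)}$ gives mass at least $1-\varepsilon$ to the $\varepsilon$-neighborhood of a translate of $V_i$.
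\end{itemize}
\end{theorem}

For $0\le d\le D$, let $\mathcal F_d$ be the family of rescaled pieces
\begin{equation}\label{family}
\varphi=\rho_{w_0}^{-1}\,\pi F\circ g_{w_0}+b .
\end{equation}
Here $w_0$ is a nonempty word, $b\in\R^d$, and $\pi:\R^D\to\R^d$ is a matrix with orthonormal rows. By Prop.~\ref{prop:iterate} the image measures $\varphi\mu$ have supports of bounded diameter. Put
\[
e_n^{(d)}=\inf_{\varphi\in\mathcal F_d}E_n(\varphi\mu),\qquad\beta_d=\min(d,s/H).
\]
Below, $x$ is a random point with law $\mu$, and $\sigma_i$ is the word in $W_i$ with $x\in\Lambda_{\sigma_i}$. The point $g_{\sigma_i}^{-1}x$ has law $\mu$ and is independent of $\sigma_i$. We begin with a superadditivity argument, as in Ref.~\cite{PS}.

\begin{prop}\label{prop:super}
Let $\varphi\in\mathcal F_d$, and let $\pi':\R^d\to\R^{d'}$ have orthonormal rows. For integers $i\ge0$, $l\ge1$ and for $\sigma\in W_i$, we have
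\begin{align}
\Ent\bigl([\pi'\varphi(x)]_{i+l}\bigm|\sigma_i=\sigma\bigr)&\ge e_l^{(d')}-O(1),\label{piece}\\
\Ent\bigl([\pi'\varphi(x)]_{i+l}\bigm|[\varphi(x)]_i\bigr)&\ge e_l^{(d')}-O(1).\label{local}
\end{align}
The limit $\lambda_d=\lim_ne_n^{(d)}/n$ exists, and $e_n^{(d)}\le\lambda_dn+O(1)$.
\end{prop}

\begin{proof}
The function $\pi'\varphi\circ g_\sigma$ is a member of $\mathcal F_{d'}$ multiplied by a number $\asymp2^{-i}$. This gives eq.~\eqref{piece}. Given $\sigma_i$, the cube $[\varphi(x)]_i$ takes $O(1)$ values. As conditioning does not increase entropy, eq.~\eqref{local} follows. When $\pi'$ is the identity it yields $e^{(d)}_{i+l}\ge e^{(d)}_i+e^{(d)}_l-O(1)$, and Fekete's lemma gives the last assertion.
\end{proof}

\begin{prop}\label{prop:growth}
Suppose that $\lambda_{d'}\ge\beta_{d'}$ for all $d'<d$, but that $\lambda_d<\beta_d$. For all $R,\varepsilon_1>0$ there is $\delta>0$ such that, for all sufficiently large $m$,
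\[
E_m(\varphi\mu*\nu)\ge(\lambda_d+\delta)\,m
\]
whenever $\varphi\in\mathcal F_d$ and $\nu$ is a probability measure on $[-R,R]^d$ with $E_m(\nu)\ge\varepsilon_1m$.
\end{prop}

\begin{proof}
After translating $\varphi$ and enlarging $R$, we may assume that $\xi=\varphi\mu$ is supported in $[-R,R]^d$. Let $l$ be a large integer, and take $\delta_0$ from Theorem~\ref{thm:hochman} with $\varepsilon=2^{-l}$. If $E_m(\xi*\nu)\ge E_m(\xi)+\delta_0m$, then $E_m(\xi*\nu)\ge(\lambda_d+\delta_0/2)m$ for large $m$.

Otherwise we obtain subspaces $V_i$. Let $\omega$ be the proportion of indices with $V_i\ne0$. Write $o_l(1)$ for quantities which tend to $0$ as $l\to\infty$, uniformly in all other data. The exceptional event in Theorem~\ref{thm:hochman} affects the averages in eq.~\eqref{multiscale} by $o_l(1)$.

If $V_i=0$, the second conclusion of that theorem gives $E_l(\nu^{(i)})=O(1)$. Hence
\[
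\varepsilon_1\le E_m(\nu)/m\le d\,\omega+o_l(1)+O(l/m).
\]
With $d_i=\dim V_i$, eq.~\eqref{local} gives
\[
\frac{\mathbb E\,E_l(\pi_i\xi^{(i)})}l+d_i\ge\lambda_{d-d_i}+d_i-o_l(1).
\]
For $d_i\ge1$ we have $\lambda_{d-d_i}+d_i\ge\beta_{d-d_i}+d_i\ge\beta_d$. The first conclusion of the theorem therefore gives
\[
E_m(\xi)/m\ge\lambda_d+\omega\,(\beta_d-\lambda_d)-o_l(1)-O(l/m).
\]
Fix $l$ large in terms of $\varepsilon_1$ and $\beta_d-\lambda_d$. For large $m$ the right side is then at least $\lambda_d+\varepsilon_1(\beta_d-\lambda_d)/(2d)$. Since $E_m(\xi*\nu)\ge E_m(\xi)-O(1)$, the assertion follows in this case too.
\end{proof}

\begin{theorem}\label{thm:entropy}
We have $\lambda_d\ge\beta_d$ for $0\le d\le D$.
\end{theorem}

\begin{proof}
The case $d=0$ is trivial. Let $d$ be the least index for which the assertion fails, and write $\lambda=\lambda_d$ and $e_n=e_n^{(d)}$. With $K$ from Prop.~\ref{prop:sep}, put
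\[
\varepsilon_1=\frac{s/H-\lambda}{4K}>0 .
\]
We fix a large integer $m$ and then let $n\to\infty$. Constants in $O(\cdot)$ are independent of $m$ and $n$, while terms $o(n)$ may depend on $m$. Put
\[
n_1=n+m\Bigl\lceil\frac H{1-H}\Bigr\rceil,\qquad L=\Bigl\lceil\frac{Kn}m\Bigr\rceil,\qquad n_2=n_1+Lm .
\]
Choose $\varphi$ as in eq.~\eqref{family} with $E_{n_2}(\varphi\mu)\le e_{n_2}+1$. Let $w\in W_n$ be a random word, chosen with probability $\mu(\Lambda_w)$ independently of $x$. Then $Y=\varphi(g_wx)$ has law $\varphi\mu$. By eq.~\eqref{local},
\[
e_{n_1}\le\Ent([Y]_{n_1})\le e_{n_2}-e_{Lm}+O(1).
\]
Hence
\begin{equation}\label{minimal}
\Ent([Y]_{n_1})=\lambda n+o(n),\qquad\Ent\bigl([Y]_{n_2}\bigm|[Y]_{n_1}\bigr)=\lambda Lm+o(n).
\end{equation}
We shall contradict the second formula.

\emph{Separation.} Let $w'$ be an independent copy of $w$. By eq.~\eqref{distortion}, the probability that $w=w'$ is at most $2^{-ns/H}$. Apply Prop.~\ref{prop:sep} with $u$ equal to the first row of $\pi$. Since $n_2\ge Kn$, the probability that $[\varphi(g_wx)]_{n_2}=[\varphi(g_{w'}x)]_{n_2}$ is at most $2\cdot2^{-ns/H}$. Jensen's inequality gives
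\begin{equation}\label{collision}
\Ent\bigl([Y]_{n_2}\bigm|x\bigr)\ge ns/H-1 .
\end{equation}

\emph{Linearization.} Put $G=\pi F$. By Prop.~\ref{prop:iterate} we have $\varphi\circ g_w=h_wG+\widetilde P_w$. Here $h_w\asymp2^{-n}$ is scalar, and $h_w$ and $\widetilde P_w$ have Lipschitz constants $O(2^{-n})$. The functions $2^nh_w$ lie in a fixed compact subset of $C(I)$. So we can divide $W_n$ into classes within which the $h_w$ differ uniformly by at most $2^{-n-m}$, and the number of classes is bounded in terms of $m$ alone. Let $\kappa$ be the class of $w$, and let $h_\kappa$ be the function $h_w$ of a fixed representative of $\kappa$.

Let $i\in\{n_1,n_1+m,\dots,n_2-m\}$. Put $\sigma=\sigma_{i-n}$, write $x=g_\sigma y$, and set
\[
z=g_\sigma x_0,\qquad Z=\varphi(g_wz).
\]
The variables $w,\sigma,y$ are independent, and $y$ has law $\mu$. By the choice of $n_1$,
\[
2^{-n}r_\sigma\le2^{-n-(i-n)/H}\le2^{-i-m}.
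\]
Also $|G(x)-G(z)|\lesssim2^{n-i}$. Therefore
\begin{equation}\label{linear}
Y=Z+h_\kappa(z)\bigl(G(g_\sigma y)-G(z)\bigr)+O(2^{-i-m}),
\end{equation}
and the middle term is $O(2^{-i})$.

Define $b_i=\Ent([Z]_{i+m}\mid\kappa,\sigma,[Z]_i)$. By independence we may replace $\sigma$ by $x$ in this conditioning. Given $\kappa$ and $x$, the middle term of eq.~\eqref{linear} is constant. Thus
\[
b_i=\Ent\bigl([Y]_{i+m}\bigm|\kappa,x\bigr)-\Ent\bigl([Y]_i\bigm|\kappa,x\bigr)+O(1).
\]
Sum over the $L$ values of $i$. Using eqs.~\eqref{minimal} and~\eqref{collision}, and $\Ent(\kappa)=o(n)$, we obtain
\begin{equation}\label{bsum}
\sum_ib_i\ge(s/H-\lambda)\,n-o(n)-O(L)\ge3\varepsilon_1Lm
\end{equation}
if $m$ is large and $n$ is large in terms of $m$.

Let $p_i$ be the probability that the conditional law of $[Z]_{i+m}$ given $(\kappa,\sigma,[Z]_i)$ has entropy at least $2\varepsilon_1m$. That entropy never exceeds $dm$. So eq.~\eqref{bsum} gives
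\begin{equation}\label{psum}
\sum_ip_i\ge\varepsilon_1L/d .
\end{equation}

\emph{Entropy growth.} Since $Y-Z=O(2^{-i})$, we have
\[
\Ent\bigl([Y]_{i+m}\bigm|[Y]_i\bigr)\ge\Ent\bigl([Y]_{i+m}\bigm|\kappa,\sigma,[Z]_i\bigr)-O(1).
\]
Given $(\kappa,\sigma,[Z]_i)$, the first two terms on the right of eq.~\eqref{linear} are independent. Divide them by $h_\kappa(z)\rho_\sigma\asymp2^{-i}$. The second term then has law $\varphi'\mu$ with $\varphi'\in\mathcal F_d$. The first has a law $\nu$ whose support has bounded diameter, and $E_m(\nu)\ge\varepsilon_1m$ on the event defining $p_i$ if $m$ is large.

On this event we apply Prop.~\ref{prop:growth}, whose $\delta$ does not depend on $m$ or $n$. Off this event we use $E_m(\varphi'\mu*\nu)\ge e_m-O(1)$. As $\lambda m\ge e_m-O(1)$, the result is
\[
\Ent\bigl([Y]_{i+m}\bigm|[Y]_i\bigr)\ge e_m+p_i\,\delta m-O(1).
\]
Summing over $i$ and using eq.~\eqref{psum}, we get
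\[
\Ent\bigl([Y]_{n_2}\bigm|[Y]_{n_1}\bigr)\ge L\Bigl(e_m+\frac{\varepsilon_1\delta}d\,m-O(1)\Bigr)\ge\Bigl(\lambda+\frac{\varepsilon_1\delta}{2d}\Bigr)Lm
\]
for large $m$. Since $Lm\ge Kn$, this contradicts eq.~\eqref{minimal} as $n\to\infty$.
\end{proof}

\section{Hausdorff Dimension}\label{sec:dim}

Put $\beta=\beta_D$. Because Theorem~\ref{thm:entropy} is uniform over all pieces, it controls coverings by cubes of unequal sizes. The following is a variant of the method of local entropy averages~\cite{HS}.

\begin{prop}\label{prop:robust}
For every $\varepsilon>0$ there is $c>0$ such that the following holds for all sufficiently large $n$. If $\varphi\in\mathcal F_D$, and $U$ is a union of at most $2^{(\beta-\varepsilon)n}$ dyadic cubes of level $n$, then $\varphi\mu(U)\le2^{-cn}$.
\end{prop}

\begin{proof}
Suppose that $\varphi\mu(U)>2^{-cn}$, and let $\mu'$ be $\mu$ conditioned on $\varphi^{-1}(U)$. Its relative entropy with respect to $\mu$ is less than $cn$. Fix $m\le n$ and put $L=\lfloor n/m\rfloor$.

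For $0\le t<L$, compare the conditional laws of $\sigma_{(t+1)m}$ given $\sigma_{tm}$ under $\mu'$ and under $\mu$. Let $\tau_t$ be the $\mu'$-expectation of their total variation distance. The chain rule for relative entropy, with the inequalities of Pinsker and Jensen, gives
\[
\frac1L\sum_t\tau_t\le\sqrt{cn/L}\le\sqrt{2cm}.
\]
Given $\sigma_{tm}$, the cube $X_t=[\varphi(g_{\sigma_{(t+1)m}}x_0)]_{(t+1)m}$ takes $O(2^{Dm})$ values. By eq.~\eqref{piece} its conditional entropy under $\mu$ is at least $e_m^{(D)}-O(1)$, for each value of $\sigma_{tm}$. Two laws on $q$ points at total variation distance $\tau$ have entropies differing by at most $\tau\log_2q+1$. Hence, for $Y=\varphi(x)$,
\[
\Ent_{\mu'}\bigl([Y]_{(t+1)m}\bigm|[Y]_{tm}\bigr)\ge\Ent_{\mu'}(X_t\mid\sigma_{tm})-O(1)\ge e_m^{(D)}-O(1+m\tau_t).
\]
Summation gives
\[
\Ent_{\mu'}([Y]_n)\ge L\bigl(e_m^{(D)}-O(1+m\sqrt{cm})\bigr).
\]
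Take $m$ large, then $c$ small, then $n$ large. By Theorem~\ref{thm:entropy} the right side exceeds $(\beta-\varepsilon)n$. This is impossible, as $[Y]_n$ takes at most $2^{(\beta-\varepsilon)n}$ values under $\mu'$.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $F:(0,\infty)\to\R^D$ be non-degenerate and nearly modular with exponent $H\in(0,1)$. For every compact interval $I\subset(0,\infty)$,
\[
\dimH F(I)\ge\min\Bigl(D,\frac1H\Bigr),\qquad
\dimH\graph(F|_I)\ge1+(1-H)\min\Bigl(D,\frac1H\Bigr).
\]
\end{theorem}

\begin{proof}
We use the following remark. Let $\gamma>0$, and let a probability measure give exponentially small mass, as $n\to\infty$, to every union of at most $2^{\gamma n}$ cubes of level $n$. Then its support has Hausdorff dimension at least $\gamma$. Otherwise the support has dyadic covers of arbitrarily small mesh with $\sum(\text{side})^\gamma\le1$. Such a cover has at most $2^{\gamma n}$ cubes of each level $n$, so its total mass is less than $1$ when the mesh is small.

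Applied to Prop.~\ref{prop:robust}, this gives $\dimH F(I)\ge\beta$.

For the graph put $\gamma=s+(1-H)\beta-2\varepsilon$, and consider at most $2^{\gamma n}$ cubes of level $n$ in $\R\times\R^D$. For $w\in W_{Hn}$ we have $r_w\asymp2^{-n}$ and $\mu(\Lambda_w)\le2^{-sn}$. Let $N_w$ count those cubes whose first side meets $\Lambda_w$. Then $\sum_wN_w\lesssim2^{\gamma n}$. So the sets $\Lambda_w$ with $N_w>2^{((1-H)\beta-\varepsilon)n}$ have total measure $O(2^{-\varepsilon n})$.

For any other $w$, project its $N_w$ cubes to $\R^D$ and dilate them by $\rho_w^{-1}\asymp2^{Hn}$. The result is covered by $O(N_w)$ cubes of level $n'=\lfloor(1-H)n\rfloor$. For large $n$ their number is at most $2^{(\beta-\varepsilon)n'}$, so Prop.~\ref{prop:robust} applies to $\rho_w^{-1}F\circ g_w$. Altogether, the image of $\mu$ under $x\mapsto(x,F(x))$ gives our cubes mass at most $O(2^{-\varepsilon n})+2^{-cn'}$. By the remark, and letting $\varepsilon\to0$,
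\[
\dimH\graph(F|_I)\ge s+(1-H)\beta .
\]
Finally let $Q\to\infty$, and use eq.~\eqref{s1} and $\beta=\min(D,s/H)$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $f_1,\dots,f_r$ be linearly independent modular forms as in section~\ref{sec:eichler}, with common weight $k>0$, group and multiplier. Let $0<H=\alpha-k/2<1$, and assume $\alpha>k$ unless all $f_i$ are cusp forms. Let $F_1,\dots,F_r$ be their Eichler integrals of order $\alpha$, and put
\[
G=A(F_1,\dots,F_r)+\psi ,
\]
where $A:\mathbb C^r\to\R^D$ is real-linear and surjective, and $\psi:\R\to\R^D$ is locally Lipschitz. Then for every interval $J\subset\R$,
\[
\dimH G(J)=\min\Bigl(D,\frac1H\Bigr),\qquad
\dimH\graph(G|_J)=\min\Bigl(1+D(1-H),\frac1H\Bigr).
\]
\end{theorem}

\begin{proof}
We may assume that $J$ is compact. The $F_i$ have a common period, so after translating $\psi$ we may also assume $J\subset(0,\infty)$. By Prop.~\ref{prop:nearly}, $G$ is nearly modular with exponent $H$. For $u\ne0$, the function $u\cdot(G-\psi)$ is the real part of the Eichler integral of a nonzero linear combination of the $f_i$. Hence $G$ is non-degenerate by Prop.~\ref{prop:rough}, and Theorem~\ref{thm:lower} gives both lower bounds.

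By Prop.~\ref{prop:upper}, $G$ satisfies eq.~\eqref{oscsum} on a cover of $J$ by $O(1/\delta)$ intervals $J'$ of length $\delta$. For $q$ slightly larger than $1/H$ we get
\[
\sum_{J'}\bigl(\delta+\osc(G,J')\bigr)^q\longrightarrow0\qquad(\delta\to0).
\]
So the graph and the image have dimension at most $1/H$. This suffices when $D\ge1/H$. When $D<1/H$ the bound for the image is trivial. In that case eq.~\eqref{oscsum} holds for $q=D$, and the number of cubes of side $\delta$ needed to cover the graph is
\[
\lesssim\sum_{J'}\bigl(1+\delta^{-1}\osc(G,J')\bigr)^D\lesssim\delta^{-1-D(1-H)} .\qedhere
\]
\end{proof}

\section{Examples}\label{sec:ex}

The dimensions of graphs and images below hold on every interval. For the modularity of the theta series, see Ref.~\cite{Shim}.

\subsection{Riemann's Function: $k=1/2$}

Take $f(\tau)=\sum_{n\in\Z}\e^{2\pi\I n^2\tau}$. Condition~\eqref{range} reads $1/2<\alpha<5/4$, and $H=\alpha-1/4$.

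\begin{itemize}
\item graph:

The graphs of $\sum_{n\ge1}n^{-2\alpha}\sin(\pi n^2x)$ and $\sum_{n\ge1}n^{-2\alpha}\cos(\pi n^2x)$ have Hausdorff dimension $9/4-\alpha$. The case $\alpha=1$ is the first formula in eq.~\eqref{main}.

\item image:

The curve $\sum_{n\ge1}n^{-2\alpha}\e^{\pi\I n^2x}$ has Hausdorff dimension $\min\bigl(2,4/(4\alpha-1)\bigr)$, which is $4/3$ for $\alpha=1$. Theorem~\ref{thm:main} allows us to add the linear term in eq.~\eqref{vortex}. This proves the second formula in eq.~\eqref{main}.
\end{itemize}

\subsection{Odd Theta Series: $k=3/2$}

For an odd periodic function $\chi\ne0$, the series $\sum_{n\ge1}n\chi(n)\e^{2\pi\I n^2\tau}$ is a cusp form of weight $3/2$. Take $\alpha=1$, so that $H=1/4$.

\begin{itemize}
\item graph:

The real and imaginary parts of $\sum_{n\ge1}\chi(n)\,n^{-1}\e^{2\pi\I n^2t}$ have graphs of Hausdorff dimension $7/4$. Consider the free Schr\"odinger evolution on $\R/\Z$ of a step function with jumps at rational points. Observed at a rational position, it is a constant plus a series of this form, after rescaling time. So whenever it is not constant, Berry's value $7/4$ for the time slices~\cite{Berry} holds in the sense of Hausdorff dimension.

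\item image:

The $m-1$ theta series which Ref.~\cite{Hik} attaches to $T(2,2m)$ are linearly independent. Their integrals of order $1$ trace a curve in $\mathbb C^{m-1}$. It has Hausdorff dimension $2$ for $m=2$, and $4$ for every $m\ge3$.
\end{itemize}

\subsection{Quantum Invariants: $f=\eta$ and $f=\eta^3$}

Let $f=\eta^{2k}$ with $k=1/2$ or $k=3/2$, where $\eta$ is Dedekind's function, and put
\[
\widetilde f(x)=\int_0^\infty f(x+\I t)\,t^{k-2}\dd t\qquad(x\in\mathbb Q).
\]
By the Mellin transformation, this is a constant multiple of the limiting value studied in Ref.~\cite{Zag1} for $k=1/2$, and in Ref.~\cite{Hik} for $k=3/2$. At $x=1/n$ it gives, up to an elementary factor, Kashaev's invariant of the trefoil and of $T(2,4)$ respectively.

For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL(2;\Z)$ with $c>0$, the substitution $t\mapsto1/(c^2t)$ gives
\[
c^{k-2}\,\widetilde f\Bigl(\frac ac\Bigr)=\I^k\,v(\gamma)\int_0^\infty f\Bigl(-\frac dc+\I t\Bigr)\dd t ;
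\]
compare Ref.~\cite{BD}. The last integral is a constant multiple of $F(-d/c)$ with $\alpha=1$. The multiplier $v(\gamma)$ is a power of $\e^{\pi\I k/6}$, and $x\mapsto x+1$ multiplies both $F$ and $\widetilde f$ by this root of unity. So the normalized values $c^{k-2}\widetilde f(a/c)$ form a set similar to $F(\mathbb Q)$. By Theorem~\ref{thm:main}, its closure has Hausdorff dimension $4/3$ for the trefoil and $2$ for $T(2,4)$.

\end{document}
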